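\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\bs}{\backslash}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Hom}{Hom}
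\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cay}{Cay}

\title[The local identity of Lapid and Mao]{On the local identity of Lapid and Mao and the irreducibility of local descents: unitary group case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be a separable quadratic extension of non-archimedean local fields and let $\tau$ be an irreducible generic representation of $\GL_n(E)$ distinguished by $\GL_n(F)$. Lapid and Mao reduced their formula for Whittaker coefficients on unitary groups to an identity for the local descent of $\tau$. Morimoto proved this identity when $n$ is even, $F$ has characteristic zero, $\tau$ is unitarizable and $\tau$ is good. We remove all four hypotheses. In particular the local descent is always irreducible. We also show that it determines $\tau$ and that every generic supercuspidal representation is a descent. The proofs are purely local.
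\end{abstract}
\maketitle

\section{Introduction}

Formulas of Ichino--Ikeda type express the square of an automorphic period through special $L$-values and integrals of local matrix coefficients. For Whittaker coefficients such a formula was conjectured by Lapid and Mao \cite{LM1}. Let $\sigma$ be a generic cuspidal representation of a quasi-split unitary group $\mathrm U_n$ over a number field, whose base change has $k$ cuspidal summands. With Tamagawa measures the formula reads
\[
|\mathcal W(\varphi)|^2=2^{-k}\,\frac{\prod_{j=1}^nL^S(j,\eta^j)}{L^S(1,\sigma,\mathrm{Ad})}\int^{st}_{N(F_S)}(\sigma(u)\varphi,\varphi)\,\psi_N(u)^{-1}\,du .
\]
By means of the descent of Ginzburg, Rallis and Soudry \cite{GRS}, Lapid and Mao \cite{LM2} reduced it to a local identity. That identity is the subject of this paper.

Let $E/F$ be a separable quadratic extension of non-archimedean local fields. Let $\tau$ be an irreducible generic representation of $\GL_n(E)$ which is \emph{distinguished}, that is, $\Hom_{\GL_n(F)}(\tau,\mathbb C)\neq0$. From the representation of $\mathrm U_{2n}$ induced by $\tau|\det|^{1/2}$ one constructs a space $\cD(\tau)$ of Whittaker functions on $\mathrm U_n$, the explicit local descent. One calls $\tau$ \emph{good} if this space is irreducible and a certain zeta integral is holomorphic at $s=\frac12$ and gives there an invariant pairing on the descent. For good $\tau$, the Whittaker integral of this pairing is a constant $c_\tau$ times a product of two Whittaker functionals. The local identity states that $c_\tau=\omega_\tau(\delta)$, where $\omega_\tau$ is the central character and $\delta\in E^\times$ has trace zero. Precise definitions are given in Section~3.

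Morimoto \cite{Mo1} proved this identity when $F$ is $p$-adic, $n$ is even and $\tau$ is unitarizable and good, following the treatment of the metaplectic group in \cite{LM3}. In \cite{Mo2} he went on to the split and archimedean places for even $n$. Using \cite{BPC} and the theta correspondence, he also proved the global formula for all $n$. Goodness is known through global arguments for local components of automorphic representations \cite{LM2}, and hence for those $\tau$ that correspond to discrete series \cite{Mo1}; see also \cite{ST} for supercuspidal descents. To our knowledge, goodness in general and the local identity for odd $n$ have remained open. Our main result is the following.

\begin{theorem}\label{intro main}
Let $F$ be a non-archimedean local field of any characteristic, $E$ a separable quadratic field extension of $F$, and $n\geq1$. Every irreducible generic distinguished representation $\tau$ of $\GL_n(E)$, unitarizable or not, is good, and
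\[
c_\tau=\omega_\tau(\delta).
\]
In particular $\cD(\tau)$ is irreducible.
\end{theorem}

Thus the descent is a map from all generic distinguished representations of $\GL_n(E)$ to the generic dual of $\mathrm U_n$. For even $n$ in characteristic zero, its behaviour on discrete series was determined globally in \cite[Appendix~A]{Mo1}. Our method gives a local proof of the next statement, in the generality of Theorem~\ref{intro main}.

\begin{theorem}\label{intro image}
The map $\tau\mapsto\cD(\tau)$ is injective. Its image contains every irreducible supercuspidal representation of $\mathrm U_n$ that is generic for the chosen Whittaker character.
\end{theorem}

\begin{remark}
We do not treat archimedean fields or the split algebra $E=F\times F$.
\end{remark}

The proof has three parts.
\begin{enumerate}
\item We show that $\cD(\tau)$ has only one Whittaker functional. This uses the symmetric space $\mathrm{Sp}_{2n}\bs\mathrm U_{2n}$, in the manner of the model transitions of \cite{LM4,Mo3}, which go back to Ginzburg, Rallis and Soudry. The exchanges of roots are organized by deforming a grading, as in \cite{GGS}.
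\item We identify the zeta integral at $s=\frac12$ with a finite sum of matrix coefficients of $\mathrm U_{2n}$, by means of Bernstein's theorem on the mirabolic pairing \cite{Be}. This gives holomorphy without unitarity, and a self-duality of $\cD(\tau)$ that forces it to be irreducible.
\item We compute $c_\tau$ on Howe vectors, that is, on eigenvectors of the compact groups of Rodier \cite{Ro} and M\oe glin--Waldspurger \cite{MW}. Lapid, Mao and Morimoto \cite{LMM} have recently used Howe vectors and root exchange to evaluate the analogous constant for symplectic groups. We work in the doubling coordinates of Piatetski-Shapiro and Rallis \cite{GPSR}, where the intertwining operator is a convolution on $\mathrm U_n$. The computation is then the same for both parities and in every characteristic.
\end{enumerate}

Section~2 fixes notation and Section~3 states the main result precisely. The three parts above occupy Sections~4, 5 and~6, and they are combined in Section~7. Theorem~\ref{intro image} is proved in Appendix~A.

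\section{Notation and preliminaries}

\subsection{Groups and group elements}
\begin{itemize}
\item $x\mapsto\bar x$ is the conjugation of $E/F$, and $E^0$ is the set of elements of trace zero. Fix $\theta\in E$ with $\theta+\bar\theta=1$ and a uniformizer $\varpi$ of $F$. We write $\cO$ and $|\cdot|$ for the integers and the normalized absolute value of $E$, and put $\nu=|\det|$.
\item $r=\lfloor n/2\rfloor$ and $r'=n-r$. The group of upper unitriangular matrices in $\GL_k(E)$ is $N_{\GL_k}$.
\item $X=E^n$ has basis $e_1,\dots,e_n$ and the hermitian form $\langle x,y\rangle=\sum_i x_i\bar y_{n+1-i}$. The span of $e_1,\dots,e_i$ is $X_i$, with $X_i=0$ for $i\le 0$ and $X_i=X$ for $i\ge n$. A star denotes the adjoint, and $x$ is \emph{skew} if $x+x^*=0$.
\item $G=\mathrm U(X)$, $N=G\cap N_{\GL_n}$, and $\fg$ is the space of skew elements of $\End(X)$. The subgroup $P'\subset G$ consists of the elements that preserve $X_r$ and act trivially on $X_{r'}/X_r$. The quotient $P'\bs G$ is compact.
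\item $\X=X^+\oplus X^-$ is the sum of two copies of $X$, the second with the opposite form, and $H=\mathrm U(\X)$. We embed $G$ in $H$ by $g\mapsto\diag(1,g)$.
\item $Y$ is the self-adjoint shift $e_i\mapsto e_{i+1}$, $e_n\mapsto 0$, acting on $X$ and on both copies in $\X$. A matrix unit sending $e_j$ to $e_i$, in any of the copies, has \emph{degree} $j-i$. Subscripts such as $\fg_d$ and $\fg_{>0}$ refer to this grading.
\item $\Delta x=(x,x)$ and $L=\Delta X$. The stabilizer of $L$ in $H$ is $P$, and $m:P\to\GL_n(E)$ is the action on $L$. Its kernel is $U=\{1+\left(\begin{smallmatrix}a&-a\\a&-a\end{smallmatrix}\right):a\in\fg\}$. Put $N_H=m^{-1}(N_{\GL_n})$. The normalized Jacquet functor of $P$ is $r_P$.
\item $\fv$ is the algebra of endomorphisms that lower the flag $0\subset X_1^+\subset\dots\subset X_r^+\subset(X_r^+)^\perp\subset\dots\subset(X_1^+)^\perp\subset\X$. Put $V=H\cap(1+\fv)$ and $J=V\rtimes G$.
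\item For odd $n$ put $\fv^\#=\fv_-=\fv$. For even $n$, remove from $\fv$ the units $e_j^-\mapsto e_r^+$ and their adjoints, for all $j$ to obtain $\fv^\#$, and for $j\le r$ to obtain $\fv_-$. The corresponding groups are $V^\#\subset V_-\subset V$. The units of $\fv$ outside $\fv_-$ give an abelian complement $V_+$ of $V_-$ in $V$.
\item $L^*$ is a Lagrangian complement of $L$ spanned by $X_r^+$, the $e_i^-$ with $i>r'$ and, for odd $n$, a vector in the plane of $e_{r+1}^\pm$. The corresponding Levi section of $m$ is $\varrho$. For $a\in\GL_r(E)$ put $p_a=\varrho(\diag(a,1))$. The subgroup $U'\subset N_{\GL_n}$ consists of the matrices whose first $r'$ columns are those of the identity.
\end{itemize}

An element $p\in J\cap P$ preserves $L\cap(X_i^+)^\perp=\Delta X_{n-i}$ for $i\le r$. Hence its image $g\in G$ lies in $P'$ and agrees with $m(p)$ on $X_{r'}$. The elements $p_a$, and $\diag(u,u)$ for $u\in N$, lie in $J\cap P$. Since $V\cap U=1$, we obtain an exact sequence
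\begin{equation}\label{stab}
1\to\varrho(U')=V\cap P\to J\cap P\to P'\to1 .
\end{equation}
The columns $r+2,\dots,n$ of $U'$ are mapped into $V^\#$. For even $n$, the column $r+1$ is mapped isomorphically onto $V_-/V^\#$.

\subsection{Characters}
Fix a non-trivial character $\psi$ of $E^0$ and put $\psi_E(x)=\psi(x-\bar x)$. On $N_{\GL_n}$ we use the character $\psi_E(\sum_i u_{i,i+1})$, again denoted by $\psi_E$.

For a $*$-stable nilpotent subalgebra $\fa\subset\End(\X)$ put $H(\fa)=H\cap(1+\fa)$. The Cayley transform
\[
\Cay(x)=(1+\theta x)(1-\bar\theta x)^{-1}=1+x+\bar\theta x^2+\cdots
\]
maps the skew elements of $\fa$ bijectively onto $H(\fa)$. Call $\fa$ \emph{admissible} if $\tr(Y\fa^2)=0$. In that case $\tr(Yx)\in E^0$ for $1+x\in H(\fa)$, and
\[
\chi(1+x)=\psi(\tr Yx)
\]
is a character of $H(\fa)$. This applies to $N$, $V_-N$ and $N_H$ (see Section~2.4). On $N$ the character $\chi$ is non-degenerate, and on $N_H$ it equals $\psi_E\circ m$.

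\subsection{Weil representation}
Put $\Omega=\ind_{V_-}^V\chi^{-1}$, on which $V^\#$ acts by $\chi^{-1}$. For odd $n$ this is a character. We then let $G$ act trivially and put $\mu=1$.

For even $n$, fix a character $\mu$ of $E^\times$ extending the quadratic character $\eta$ of $E/F$. Then $\Omega$ extends to $J$ in such a way that
\begin{equation}\label{weil}
(\Omega(p)\Phi)(v)=\mu(\det a)^{-1}|\det a|^{1/2}\,\Phi(p^{-1}vp),\qquad p\in P',\ a=p|_{X_r},
\end{equation}
and the long Weyl element acts by a multiple of a Fourier transform on $V_+$. The usual construction also works in characteristic two. Indeed, the Stone--von Neumann theorem gives a projective representation of $G$. By Weil's argument on the big cell \cite[nos.~42--43]{We}, its lift \eqref{weil} extends to $G$ provided that the Weil index of $\psi(\delta h(x,x))$ is a constant times $\eta(\det h)$ for non-degenerate hermitian forms $h$ of rank $r$. This follows from \cite[Lemma~1.2]{JL} on diagonalizing $h$.

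\subsection{Exchange of roots}
Let $\fb,\fb'$ be admissible algebras with $(\fb+\fb')^2\subset\fb\cap\fb'$. Put $B=H(\fb)$, $B'=H(\fb')$ and $C=B\cap B'$. The groups $\cY=C\bs B$ and $\cX=C\bs B'$ are the spaces of skew elements of $\fb$ and $\fb'$ modulo $\fb\cap\fb'$. They are paired by $\{y,x\}=\tr(Y[y,x])\in E^0$. Assume that this pairing embeds $\cY$ in $\Hom_F(\cX,E^0)$.

\begin{lemma}[cf.~{\cite[\S7.1]{GRS}}]\label{exchange}
Let $\Pi$ be a smooth representation of $H$. For $\lambda'\in\Hom_{B'}(\Pi,\chi)$ put $\lambda(f)=\int_{\cY}\lambda'(yf)\chi(y)^{-1}dy$.
\begin{enumerate}
\item The integrand is compactly supported, so that $\lambda\in\Hom_B(\Pi,\chi)$.
\item Suppose that $\Pi_{B',\,\chi\cdot\psi\circ\xi}=0$ for all $\xi\in\Hom_F(\cX,E^0)$ outside $\cY$. Then $\lambda'\mapsto\lambda$ is the transpose of an isomorphism $\Pi_{B,\chi}\simeq\Pi_{B',\chi}$.
\item Suppose that $f$ transforms by $\chi$ under compact open subgroups of $B$ and $B'$ with images $\cY_0$ and $\cX_0$, and that $\cY_0$ is the annihilator of $\cX_0$. Then $\lambda(f)=\vol(\cY_0)\lambda'(f)$.
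\end{enumerate}
\end{lemma}

\begin{proof}
The relation $\lambda'(yxf)=\chi(x)\psi(\{y,x\})\lambda'(yf)$ gives (1) and (3). After twisting by $\chi^{-1}$, the groups $\cX$ and $\cY$ act on $\Pi_{C,\chi}$. The first action makes it the space of compactly supported sections of an $\ell$-sheaf on the dual of $\cX$, and $\cY$ acts by translations. In (2) this sheaf is supported on one free orbit. Hence $\Pi_{C,\chi}\simeq C_c^\infty(\cY)\otimes\Pi_{B',\chi}$, and we take $\cY$-coinvariants.
\end{proof}

We join $V_-N$ to $N_H$ by a chain of such exchanges, in two parts.

\emph{First part.} Put $\rho_i=\frac{n+1}2-i$. For $0<t\le1$ give $e_i^+$ the weight $\rho_i$ and $e_i^-$ the weight $t\rho_i$. Let $\fs_t$ be spanned by the units of positive degree in the two diagonal blocks, together with the units in the off-diagonal blocks that raise the weight by more than $\frac12$. A product of two of the latter has degree at least two, so $\fs_t$ is admissible. We have $H(\fs_t)=V_-N$ for small $t$, and $\fs_1=\End(\X)_{>0}$.

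The algebra changes at finitely many $t<1$. At such a $t$, the off-diagonal units of weight $\frac12$ come in pairs $e_j^-\mapsto e_i^+$ and $e_{i+1}^+\mapsto e_j^-$, where $\rho_j\ne0$ by parity. One member of each pair leaves and the other enters, and $\tr(Y[\cdot,\cdot])$ pairs each with its partner only. So we are in the situation of Lemma~\ref{exchange} with a perfect pairing. A unit that leaves belongs to $\fv_-$ and never returns.

\emph{Second part.} For $0\le k\le n$ let $\fr_k$ be the algebra that lowers the self-dual filtration $X_i^++X_i^-+\Delta X_{i+k}$, $i\in\mathbb Z$. It is admissible because $Y$ raises this filtration by one step. With respect to $\X=L\oplus X^-$, the four blocks of $\fr_k$ have the degrees
\[
\begin{pmatrix}\ge1&\ge1-k\\ \ge1+k&\ge1\end{pmatrix}.
\]
Hence $\fr_0=\fs_1$, $H(\fr_n)=N_H$ and $(\fr_k+\fr_{k+1})^2\subset\fr_k\cap\fr_{k+1}$. For the pair $(\fr_k,\fr_{k+1})$ we have $\cY=\fg_{k+1}$, with representatives in $N$, and $\cX=\fg_{-k}$, with representatives in $U$. Up to sign the pairing is the restriction of
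\begin{equation}\label{gpair}
\{y,x\}=\tr(Y[y,x]),\qquad y\in\fg_{>0},\ x\in\fg_{\le0}.
\end{equation}
The centralizer of $Y$ in $\End(X)$ is $E[Y]$. So \eqref{gpair} has zero left kernel, and its right kernel is $\fg_Y=\fg\cap E[Y]$.

Composing all the steps, we obtain a map $\lambda\mapsto\lambda^\flat$ from $\Hom_{N_H}(\Pi,\chi)$ to $\Hom_{V_-N}(\Pi,\chi)$. At every step $\cY$ has representatives in $V_-N$, and $V_-N\cap B'\subset B$. In the second part this inclusion holds because an element of $\fr_{k+1}$ of degree $\le0$ has the form $\left(\begin{smallmatrix}a&-a\\a&-a\end{smallmatrix}\right)$, and so lies in $\fs_t$ only if it is zero. Thus $\lambda^\flat(f)$ is a finite linear combination of values $\lambda(hf)$ with $h\in V_-N$. Moreover, for a suitable measure,
\begin{equation}\label{flat}
\lambda^\flat(f)=\int_{(V\cap P)\bs V_-}\lambda(vf)\chi(v)^{-1}\,dv
\end{equation}
whenever this integral converges absolutely.

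\section{Statement of the main result}

\subsection{The local transform}
Let $\tau$ be an irreducible generic representation of $\GL_n(E)$, with a non-zero $\psi_E$-Whittaker functional $\lambda$. Let $I(\tau,s)$ be the space of smooth $f:H\to\tau$ with $f(ph)=\nu(m(p))^{s+n/2}\tau(m(p))f(h)$. By a \emph{section} $f_s$ we mean a vector of this induced representation formed over the ring $\mathbb C[q_E^{\pm s}]$. The form $f\mapsto\lambda(f(1))$ lies in $\Hom_{N_H}(I(\tau,s),\chi)$, and we denote it by $\lambda$ as well. For $\Phi\in\Omega$ and $x\in J$ put
\[
A(f,\Phi)(x)=\int_{V_-\bs V}\lambda^\flat(vxf)\,(\Omega(x)\Phi)(v)\,dv .
\]
This is left $V$-invariant, and it is a $\chi$-Whittaker function on $G=J/V$. The map $A$ is $J$-equivariant, and on sections it is a polynomial in $q_E^{\pm s}$. By \eqref{flat}, in the case of absolute convergence,
\begin{equation}\label{Aint}
A(f,\Phi)(x)=\int_{(V\cap P)\bs V}\lambda(f(vx))\,(\Omega(vx)\Phi)(1)\,dv .
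\end{equation}
So $A$ is the Fourier--Jacobi transform ($n$ even) or the Bessel transform ($n$ odd) of \cite{GRS,LM2}, written in doubling coordinates.

Choose $w\in H$ with $\langle w^{-1}\Delta a,\Delta b\rangle=\langle a,b\rangle$, and put $\tau^*(a)=\tau(a^{*-1})$. Then $\tau^*\simeq\bar\tau^\vee$, where $\bar\tau$ is the Galois conjugate, and $\lambda$ is also a $\psi_E$-Whittaker functional of $\tau^*$. Let $M(s):I(\tau,s)\to I(\tau^*,-s)$ be the meromorphic continuation of $M(s)f(h)=\int_Uf(wuh)\,du$.

Both $PwU$ and $PG$ are open and dense, and $P\cap G=1$. We normalize the Haar measures of $U$ and $G$ so that they give the same integral over $P\bs H$. If $x\in G$ and $x^{-1}=pwu$, then the equality $\langle x\Delta a,\Delta b\rangle=\langle(1-x)a,b\rangle$ shows that $m(p)^{-1}=1-x$. Hence $du=\nu(1-x)^{-n}dx$, and for $\operatorname{Re}s\gg0$
\begin{equation}\label{conv}
M(s)f(h)=\int_G\nu(1-x)^{s-n/2}\,\tau(1-x)f(x^{-1}h)\,dx .
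\end{equation}

\subsection{Explicit local descent}
Put $\Xi=\GL_n(F)\bs\GL_n(E)$. We view cuspidal supports as elements of the free abelian group on the cuspidal representations of all $\GL_k(E)$. Twisting by $\nu$ and the involution $\rho\mapsto\rho^*=\bar\rho^\vee$ act on this group.

\begin{lemma}[cf.~\cite{Fl}]\label{selfdual}
Every irreducible subquotient of $C_c^\infty(\Xi)$ has $*$-invariant cuspidal support.
\end{lemma}

\begin{proof}
The matrices $\bar g^{-1}g$ and $g\bar g^{-1}$ are conjugate in $\GL_n(E)$. The space of matrices intertwining them is Galois stable, so they are conjugate under $\GL_n(F)$. Hence the anti-involution $g\mapsto\bar g^{-1}$ preserves every double coset of $\GL_n(F)$, and so it fixes every bi-invariant distribution \cite[\S6]{BZ1}. Apply this to the convolution of an element $\mathfrak z$ of the Bernstein centre with the Haar measure of $\GL_n(F)$. It follows that $\mathfrak z$ and its transform $\rho\mapsto \mathfrak z(\rho^*)$ act in the same way on $C_c^\infty(\Xi)$.
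\end{proof}

From now on $\tau$ is distinguished. A generic representation is determined by its cuspidal support, so $\tau^*\simeq\tau$, and $\tau^\vee\simeq\bar\tau$ is distinguished too. We identify $\tau^*$ with $\tau$ by the isomorphism that preserves $\lambda$.

\begin{lemma}\label{regular}
For $s=\pm\frac12$, exactly one term of the Jordan--H\"older series of $\nu^{1/2}\,r_P(I(\tau,s))$ has $*$-invariant cuspidal support. This term is $\tau$. For $s=\frac12$ it comes from the open cell $PwU$.
\end{lemma}

\begin{proof}
By \cite[Theorem~9.7]{Ze}, $\tau$ is induced from the essentially square-integrable representations attached to pairwise unlinked segments. These segments are permuted by $*$. By the geometric lemma \cite{BZ2}, $r_P(I(\tau,s))$ is glued from representations induced by $\nu^s\rho\otimes(\nu^s\rho')^*$, where $\rho\otimes\rho'$ runs over the constituents of the Jacquet modules of $\tau$ of type $(k,n-k)$, $0\le k\le n$. Here $\supp\rho$ is a sum of upper ends of the segments, and $\supp\rho'$ is the sum of the remaining lower ends.

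Put $\Sigma=\supp\rho$ if $s=\frac12$, and $\Sigma=\supp\rho'^*$ if $s=-\frac12$. Then $\Sigma$ is a sum of upper ends and $\Sigma^*$ is a sum of lower ends. The support of the term, twisted by $\nu^{1/2}$, is $\supp\tau+\nu\Sigma-\Sigma^*$. It differs from its $*$-transform by $(1+\nu^{-1})(\nu\Sigma-\Sigma^*)$. So it is invariant only if $\nu\Sigma=\Sigma^*$.

Suppose that $\nu\Sigma=\Sigma^*\neq0$. Take a longest segment among those that contribute to $\Sigma$ or to $\Sigma^*$. If it contributes to $\Sigma$, the successor of its last element lies in another contributing segment. If it contributes to $\Sigma^*$, the same holds for the predecessor of its first element. In both cases the two segments are linked, a contradiction. Hence $\Sigma=0$, which gives the stated term.
\end{proof}

\begin{proposition}\label{Mprop}
The operator $M(s)$ is holomorphic at $s=\frac12$, and $M:=M(\frac12)$ spans $\Hom_H(I(\tau,\frac12),I(\tau,-\frac12))$. Its image is the unique irreducible subrepresentation of $I(\tau,-\frac12)$.
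\end{proposition}

In characteristic zero the holomorphy is \cite[Proposition~2.1]{LM2}.

\begin{proof}
By Frobenius reciprocity and Lemma~\ref{regular}, an intertwining operator $T$ is determined by the values $Tf(1)$ for $f$ supported in the open cell, and the space of such operators has dimension at most one. For these $f$, the map $f\mapsto M(s)f(1)$ is entire and non-zero. So the leading Laurent coefficient of $M(s)$ at $\frac12$ is its constant term.

Every non-zero subrepresentation of $I(\tau,-\frac12)$ has $\nu^{-1/2}\tau$ in its Jacquet module. By second adjointness, so does every non-zero quotient of $I(\tau,\frac12)$. As this constituent occurs only once, the last assertion follows.
\end{proof}

\begin{definition}
The \emph{explicit local descent} $\cD(\tau)$ is the span of the Whittaker functions $A(Mf,\Phi)$, for $f\in I(\tau,\frac12)$ and $\Phi\in\Omega$.
\end{definition}

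\subsection{Good representations}
The superscript $\vee$ marks the objects attached to $(\tau^\vee,\psi^{-1},\mu^{-1})$ in place of $(\tau,\psi,\mu)$, such as $\Omega^\vee$, $A^\vee$, $M^\vee$ and the descent $\cD^\vee$. Groups act on functions by right translation. For $W^\vee\in\cD^\vee$ put
\[
Z(s,f,\Phi,W^\vee)=\int_{N\bs G}A(f_s,\Phi)(g)\,W^\vee(g)\,dg .
\]

\begin{definition}[{cf.~\cite[\S5.3]{LM2}}]
We say that $\tau$ is \emph{good} if the following hold.
\begin{enumerate}
\item $\cD(\tau)$ and $\cD^\vee$ are irreducible.
\item $Z(s,f,\Phi,W^\vee)$ converges for $\operatorname{Re}s\gg0$, and its continuation is holomorphic at $s=\frac12$.
\item $Z(\frac12,f,\Phi,W^\vee)=[A(Mf,\Phi),W^\vee]$ for a non-degenerate $G$-invariant pairing on $\cD(\tau)\times\cD^\vee$.
\end{enumerate}
\end{definition}

We write $\int_N^{st}$ for the eventual value of the integral over the compact open subgroups $N_j$ of Section~6, which exhaust $N$. It exists for matrix coefficients by Lemma~\ref{rodier}(3), and it agrees with the stable integral of \cite[\S2]{LM1}. The precise form of Theorem~\ref{intro main} is the following.

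\begin{theorem}\label{main}
Every irreducible generic distinguished $\tau$ is good. For all $f\in I(\tau,\frac12)$, $\Phi\in\Omega$ and $W^\vee\in\cD^\vee$,
\begin{equation}\tag{MI}
\int_N^{st}Z(\tfrac12,f,\Phi,uW^\vee)\,\chi(u)\,du=\omega_\tau(\delta)\,A(Mf,\Phi)(1)\,W^\vee(1).
\end{equation}
\end{theorem}

With $M$ normalized by \eqref{conv}, the identity does not depend on any choice of Haar measures.

\section{Uniqueness of the Whittaker functional}

Let $\fc_0(x,y)=(\bar y,\bar x)$, an antilinear involution of $\X$, and let $S$ be its centralizer in $H$. We identify $S\bs H$ with the set of involutions $\fc=h^{-1}\fc_0h$, and put $\cS=C_c^\infty(S\bs H)$. Each form $(u,v)_\fc=\langle u,\fc v\rangle$ is $E$-bilinear and alternating, and its adjoint is $x^\dagger=\fc x^*\fc$. Thus $S\simeq\mathrm{Sp}_{2n}(F)$, and $S\cap P$ is a Siegel parabolic subgroup with Levi factor $\GL_n(F)$.

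Suppose that a character of a unipotent subgroup is non-trivial on the stabilizer of each point of an invariant locally closed set. Then this set contributes nothing to the twisted coinvariants \cite[\S6]{BZ1}. We apply this principle through the next lemma.

\begin{lemma}\label{relevant}
Let $\fa$ be a $*$-stable nilpotent ideal of a parabolic subalgebra of $\End(\X)$. Let $\phi$ be a linear form on $\fa/\fa^2$ with $\phi(x^*)=\overline{\phi(x)}$. Suppose that the character $1+x\mapsto\psi(\phi(x))$ is trivial on the stabilizer of $\fc$ in $H(\fa)$. Then $\phi(x)=\tr(Y'x)$ for some $Y'\in\End(\X)$ such that $Y'^\dagger=Y'$ and every cyclic subspace $E[Y']u$ is isotropic for $(\cdot,\cdot)_\fc$.
\end{lemma}

\begin{proof}
Call $y$ alternating if $(yu,u)_\fc=0$ for all $u$. The algebra $\fb=\fa\cap\fa^\dagger$ is stable under $\dagger$ and is defined over $F$ for the rational structure given by $\fc$. The flag of the parabolic subalgebra has an adapted basis that is symplectic up to order. In this basis $\fa$, $\fb$ and the powers $\fb^i$ are spanned by matrix units. So every alternating element of $\fb^i$ is of the form $d+d^\dagger$ with $d\in\fb^i$. By linearity the same holds for rational elements.

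Let $x\in\fb$ be rational with $x+x^\dagger=0$, and start from $g=1+x$. Then $gg^\dagger-1$ is alternating and lies in $\fb^i$ with $i=2$. Write it as $d+d^\dagger$ and replace $g$ by $(1-d)g$, which increases $i$. After finitely many steps we reach $g\in1+x+\fb^2$ in the stabilizer of $\fc$. Hence $\psi(\phi(x))=1$. As this holds for all multiples of $x$ by $F$, we get $\phi(x)=0$.

Therefore $\phi$ extends to a linear form on $\End(\X)$ that vanishes on $\{x:x+x^\dagger=0\}$. Such a form is $\tr(Y'x)$ with $Y'$ alternating. Then $Y'^\dagger=Y'$, and all powers of $Y'$ are alternating.
\end{proof}

\begin{proposition}\label{Sprop}
\begin{enumerate}
\item The hypothesis of Lemma~\ref{exchange}(2) holds for $\cS$ at every step of the chain.
\item Restriction to the closed set $S\bs SP$ induces a surjection $r_P(\cS)\to\nu^{-1/2}C_c^\infty(\Xi)$, whose kernel has zero $(N_{\GL_n},\psi_E)$-coinvariants.
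\end{enumerate}
\end{proposition}

\begin{proof}
(1) In the first part of the chain there is nothing to check. For the pair $(\fr_k,\fr_{k+1})$, a form $\xi$ lies outside $\cY$ exactly when it is non-zero on $E^0Y^k$. The character $\chi\cdot\psi\circ\xi$ is then given by $\phi(x)=\tr((Y+R)x)$, where $R$ kills $X^-$ and $\Delta X_k$, where $R\Delta e_i=z_ie_{i-k}^-$ for $i>k$, and where $\sum z_i\ne0$. We have
\[
(Y+R)^{n+k}\Delta e_1=\Bigl(\sum z_i\Bigr)e_n^-\neq0 .
\]
The operator $Y+R$ is homogeneous for the grading that splits the filtration of $\fr_{k+1}$, and it raises that filtration by one step. Any $Y'$ representing $\phi$ differs from $Y+R$ by an operator that preserves the filtration. So the vectors $Y'^i\Delta e_1$ with $0\le i\le n+k$ are independent. Their span has dimension greater than $n$ and cannot be isotropic. By Lemma~\ref{relevant}, no point of $S\bs H$ contributes.

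(2) Suppose that $\chi$ is trivial on the stabilizer of $\fc=h^{-1}\fc_0h$ in $N_H$. The operator $Y'$ of Lemma~\ref{relevant} differs from $Y$ by an operator preserving each $\Delta X_i$. Hence $E[Y']\Delta e_1=L$. So $L$ is Lagrangian for $(\cdot,\cdot)_\fc$, that is, $\fc L=L$. By Witt's theorem for $S$ we get $h\in SP$. Thus the complement of $S\bs SP$ does not contribute to the $(N_H,\chi)$-coinvariants.

Finally, $\GL_n(F)$ acts on $U/(U\cap S)$ with modulus $\nu^{(n-1)/2}$, while $\delta_P^{1/2}=\nu^{n/2}$. So the normalized Jacquet module of $C_c^\infty(S\bs SP)$ is $\nu^{-1/2}C_c^\infty(\Xi)$.
\end{proof}

Since $\tau^\vee$ is distinguished, there is a surjection $C_c^\infty(\Xi)\to\tau$. By (2) and Frobenius reciprocity it gives a non-zero map $\cS\to I(\tau,-\frac12)$. Let $\Pi_\tau$ be its image, and put $\widetilde\cD(\tau)=A(\Pi_\tau\otimes\Omega)$. By Proposition~\ref{Mprop}, $\Pi_\tau$ contains the image of $M$, so $\cD(\tau)\subset\widetilde\cD(\tau)$.

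\begin{corollary}\label{multone}
The spaces $\widetilde\cD(\tau)_{N,\chi}$ and $\cD(\tau)_{N,\chi}$ have dimension at most one.
\end{corollary}

\begin{proof}
The restriction of $\Omega$ to $VN$ is compactly induced from the character $\chi^{-1}\otimes 1$ of $V_-N$. So $\widetilde\cD(\tau)_{N,\chi}$ is a quotient of $(\Pi_\tau)_{V_-N,\chi}$. By Proposition~\ref{Sprop}(1) this is isomorphic to $(\Pi_\tau)_{N_H,\chi}$, whose dimension is the number of generic constituents of $r_P(\Pi_\tau)$. By Proposition~\ref{Sprop}(2), these constituents are subquotients of $\nu^{-1/2}C_c^\infty(\Xi)$. Lemmas~\ref{selfdual} and~\ref{regular} leave at most one. The claim for $\cD(\tau)$ follows by exactness.
\end{proof}

\section{A bilinear form}

\subsection{An identity on the general linear group}
For $\xi\in\tau$ and $\xi^\vee\in\tau^\vee$, with Whittaker functions $W_\xi$ and $W_{\xi^\vee}$, and for $k\le n-1$, put
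\[
I_k(\xi,\xi^\vee,s)=\int_{N_{\GL_k}\bs\GL_k(E)}(W_\xi W_{\xi^\vee})(\diag(a,1))\,|\det a|^{s+k+1-n}\,da .
\]
This converges for $\operatorname{Re}s\gg0$ and is rational in $q_E^{-s}$. We use the following theorem of Bernstein \cite[\S6]{Be}: \emph{for every irreducible generic $\tau$, the function $I_{n-1}$ is holomorphic at $s=0$, and its value there is a non-zero $\GL_n(E)$-invariant pairing.} We take this value as the pairing on $\tau\times\tau^\vee$.

Let $x\in E^k$ stand for the unipotent matrix with $x$ above the diagonal in column $k+1$. For a lattice $\mathcal L\subset E^k$ and compatible measures,
\begin{equation}\label{step}
\int_{\mathcal L}I_k(\tau(x)\xi,\xi^\vee,s)\,\psi_E(x_k)^{-1}\,dx=I_{k-1}(\xi,\xi^\vee,s),
\end{equation}
provided that $\xi$ and $\xi^\vee$ are fixed by the matrices that differ from the identity by an element of $\mathcal L^\perp$ in row $k$. Indeed, integration over $x$ confines the last row of $a$ to $(0,\dots,0,1)+\mathcal L^\perp$.

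Put $d=\diag(1_{r'},\varpi^{l_1},\dots,\varpi^{l_r})$, where $l_1>0$ and $l_{i+1}>10n\,l_i$. Let $J\cap P$ act on $\tau\otimes\Omega$ by $(\tau\circ m)\otimes\Omega$, and put $\ell(\xi\otimes\Phi)=\lambda(\xi)\Phi(1)$. For $T\in\tau\otimes\Omega$ and $T^\vee\in\tau^\vee\otimes\Omega^\vee$ define
\[
b(T,T^\vee,s)=\int_{N_{\GL_r}\bs\GL_r(E)}\ell(p_aT)\,\ell^\vee(p_aT^\vee)\,|\det a|^{s-r}\,da .
\]
It depends only on the images of $T$ and $T^\vee$ in the $V\cap P$-coinvariants.

\begin{lemma}\label{GLlemma}
The integral $b(T,T^\vee,s)$ converges for $\operatorname{Re}s\gg0$, and its continuation is holomorphic at $s=0$. Let $U_0\subset U'$ be a subgroup that is a product of lattices in the columns. Then for large $j$
\[
b(T,T^\vee,0)=\int_{d^jU_0d^{-j}}\langle\varrho(u)T,T^\vee\rangle\,du .
\]
\end{lemma}

\begin{proof}
Let $T=\xi\otimes\Phi$ and $T^\vee=\xi^\vee\otimes\Phi^\vee$. For $\operatorname{Re}s\gg0$ we integrate $I_{n-1}(\tau(u)\xi,\xi^\vee,s)\langle\Omega(\varrho(u))\Phi,\Phi^\vee\rangle$ over $d^jU_0d^{-j}$, beginning with the last column.

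The columns $n,\dots,r+2$ act on $\Omega$ by $\chi^{-1}$. The lattice in column $r'+i$ contains $\varpi^{-j(l_i-l_{i-1})+O(1)}\cO^{r'+i-1}$, where $l_0=0$. The translates of $\xi$ by the earlier columns are fixed by a congruence subgroup of level $\varpi^{2jl_{i-1}+O(1)}$. So \eqref{step} applies to each of these columns once $j$ is large, independently of $s$, and we arrive at $I_r$. For odd $n$ this is $b(T,T^\vee,s)$.

For even $n$ the column $r+1$ remains. Identify $V_-\bs V$ with the row vectors $y\in E^r$, so that this column acts by multiplication by $\psi_E(-yx)$. The trivial coset is then $\varepsilon=(0,\dots,0,1)$. The coefficient of $\Omega$ is the Fourier transform of $\Phi\Phi^\vee$, so the last integration inserts the factor $(\Phi\Phi^\vee)(\varepsilon a)$ into $I_r$. On the other hand, $p_a$ acts on this column by $a$, and \eqref{weil} gives
\[
(\Omega(p_a)\Phi)(1)\,(\Omega^\vee(p_a)\Phi^\vee)(1)=|\det a|\,(\Phi\Phi^\vee)(\varepsilon a).
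\]
Again we obtain $b(T,T^\vee,s)$.

In both cases $b$ is a finite linear combination of integrals $I_{n-1}$, and Bernstein's theorem applies.
\end{proof}

\subsection{The zeta integral as a matrix coefficient}
Put $t=\varrho(d)$. Let $V_0$ be the stabilizer in $V$ of a lattice of $\X$ that is a sum of lattices in the eigenspaces of $t$. The groups $V_j=t^jV_0t^{-j}$ exhaust $V$, and the centralizer of $t$ in $J$ maps onto $G$.

\begin{proposition}\label{pairing}
Let $f_s$ and $f_{s'}^\vee$ be sections for $\tau$ and $\tau^\vee$. The integral
\[
B(f_s,\Phi;f^\vee_{s'},\Phi^\vee)=\int_{N\bs G}A(f_s,\Phi)(g)\,A^\vee(f^\vee_{s'},\Phi^\vee)(g)\,dg
\]
converges for $\operatorname{Re}(s+s')\gg0$, and its continuation is holomorphic at every point with $s+s'=0$. At such a point, for a suitable Haar measure on $V$ and all large $j$,
\begin{equation}\label{mc}
B(f,\Phi;f^\vee,\Phi^\vee)=\int_{V_j}\langle vf,f^\vee\rangle\,\langle\Omega(v)\Phi,\Phi^\vee\rangle\,dv .
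\end{equation}
\end{proposition}

\begin{proof}
We first reduce to the open orbit, as in \cite[Chapters~5 and~6]{GRS}. By Witt's theorem, the Lagrangians $L'$ with $L'\cap X_r^+=0$ form a single $J$-orbit, which is open and contains $L$. For any other $L'$, let $i\le r$ be maximal such that $L'$ contains a vector $a\in e_i^++X_{i-1}^+$.

If $i<r'$, then $L'\cap X_{i+1}^+=L'\cap X_i^+$. For $i<r$ this holds by maximality, and for $i=r<r'$ because the vectors of $X^+_{r+1}$ outside $X_r^+$ are anisotropic. Hence some $a'\in L'\cap(X_i^+)^\perp$ has $\langle e_{i+1}^+,a'\rangle\ne0$. If $i=r=r'$, take $a'=a$.

For $y\in E$ put $x=y\langle\cdot,a'\rangle a$. The element $1+x-x^*$ lies in $V^\#$ and in the unipotent radical of the stabilizer of $L'$. On it $\chi$ takes the value $\psi_E(y\langle e^+_{i+1},a'\rangle)$. So the complement of the open orbit contributes nothing to the $(V^\#,\chi)$-coinvariants. We may therefore average the two sections against $\chi^{\mp1}$ over a large compact subgroup of $V^\#$, and assume that they are supported in $PJ$. This changes neither side of \eqref{mc}.

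Put $\mathbf f(x)=f_s(x)\otimes\Omega(x)\Phi$ for $x\in J$, a function with compact support modulo $J\cap P$. Let $T(x)=\int_{(V\cap P)\bs V}\mathbf f(vx)\,dv$, taken in the $V\cap P$-coinvariants. Define $\mathbf f^\vee$ and $T^\vee$ in the same way. The modulus of $p_a$ is $1$ on $V$ and $|\det a|^r$ on $V\cap P$. So \eqref{Aint} gives
\[
A(f_s,\Phi)(p_ax)=|\det a|^{s+n/2-r}\,\ell(p_aT(x)).
\]
The modulus of $P'$ is $|\det a|^{n-r}$. Therefore
\begin{equation}\label{Bb}
B(f_s,\Phi;f_{s'}^\vee,\Phi^\vee)=\int_{P'\bs G}b(T(g),T^\vee(g),s+s')\,dg .
\end{equation}
The outer integral is a finite sum, and $T,T^\vee$ are polynomial in $q_E^{\pm s},q_E^{\pm s'}$. Lemma~\ref{GLlemma} now gives the convergence and the holomorphy.

Let $s+s'=0$. The pairing of the induced representations can be computed on the open orbit. So the right side of \eqref{mc} equals
\[
\int_{(J\cap P)\bs J}\ \int_{xV_jx^{-1}}\langle\mathbf f(vx),\mathbf f^\vee(x)\rangle\,dv\,dx ,
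\]
where $x$ may be taken in a fixed compact set. Write $x=v'x'$ with $v'\in V$ and $x'$ commuting with $t$. For large $j$ we have $xV_jx^{-1}=t^j(x'V_0x'^{-1})t^{-j}$. This group meets $P$ in $\varrho(d^jU_0d^{-j})$, for one of finitely many $U_0$ as in Lemma~\ref{GLlemma}. It also covers the support of $v\mapsto\mathbf f(vx)$ modulo $V\cap P$. By that lemma the inner integral is $b(T(x),\mathbf f^\vee(x),0)$. Integrating along the fibres of $(J\cap P)\bs J\to P'\bs G$ gives \eqref{Bb}.
\end{proof}

\begin{corollary}\label{form}
Condition (2) in the definition of goodness holds. There are a $G$-invariant pairing $[\cdot,\cdot]$ on $\cD(\tau)\times\cD^\vee$ and a constant $\kappa\neq0$ such that
\[
[A(Mf,\Phi),A^\vee(M^\vee f^\vee,\Phi^\vee)]=B(f,\Phi;M^\vee f^\vee,\Phi^\vee)=\kappa\,B(Mf,\Phi;f^\vee,\Phi^\vee)
\]
for $f\in I(\tau,\frac12)$ and $f^\vee\in I(\tau^\vee,\frac12)$. In particular $Z(\frac12,f,\Phi,W^\vee)=[A(Mf,\Phi),W^\vee]$.
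\end{corollary}

\begin{proof}
The integral $Z$ is the restriction of $B$ to $s'=-\frac12$, which gives (2). By Proposition~\ref{Mprop} the transpose of $M^\vee$ is $\kappa M$ with $\kappa\ne0$. So \eqref{mc} gives the second equality.

The middle term can be computed by continuation in $s$ alone. Hence it depends on $f^\vee\otimes\Phi^\vee$ only through $A^\vee(M^\vee f^\vee,\Phi^\vee)$. The last term can be computed by continuation in $s'$ alone. Hence it depends on $f\otimes\Phi$ only through $A(Mf,\Phi)$. So the pairing is well defined.
\end{proof}

\section{Howe vectors}

\subsection{Compact subgroups}
Let $j$ be large and $\alpha=\varpi^j$. Choose $\beta\in E^\times$ such that $\alpha^2\beta\cO$ is the largest fractional ideal on which $\psi_E$ is trivial. Let $\fA\subset\End(X)$ be the $*$-stable order of matrices whose entries of degree $k$ lie in $\beta^k\cO$ for every $k$. Thus $Y\in\beta\fA$. Put
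\[
K_L=1+\alpha\fA,\quad K=G\cap K_L,\quad K_H=H\cap(1+\alpha\,\mathrm{Mat}_2(\fA)),\quad N_j=N\cap K,\quad\Lambda=\fg\cap\alpha\fA .
\]
As $j\to\infty$, the parts of positive degree become arbitrarily large and the parts of degree $\le0$ shrink to the identity. The Cayley transform maps $\Lambda$ onto $K$, and similarly for $K_H$.

We write $O(\alpha^k)$ for an element of $\alpha^k\varpi^{-c}\fA$ or $\alpha^k\varpi^{-c}\mathrm{Mat}_2(\fA)$, with $c$ independent of $j$. Then $\tr(Y\,O(\alpha^3))$ tends to zero.

The formula $\chi_L(1+x)=\psi_E(\tr Yx)$ defines a character of $K_L$. Every $k\in K_H$ is uniquely a product $k_+k_-$ in $K_H$, with $k_+-1$ of positive degree and $k_--1$ of degree $\le0$. This factorization respects every graded subalgebra. Put $\chi_K(k)=\chi(k_+)$. It agrees with $\chi$ on every group of the chain, and with $\chi_L\circ m$ on $P\cap K_H$.

\begin{lemma}[cf.~\cite{Ro,MW}]\label{rodier}
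For large $j$ the following hold.
\begin{enumerate}
\item $\chi_K$ is a character of $K_H$.
\item For the pairing $\psi(\{\cdot,\cdot\})$ of \eqref{gpair}, the annihilator of $\Lambda_{\le0}$ is $\Lambda_{>0}$, and that of $\Lambda_{>0}$ is $\Lambda_{\le0}+\fg_Y$.
\item Let $e_K$ and $e_{N_i}$ be the idempotents of $(K,\chi_K)$ and $(N_i,\chi)$. Then $e_Ke_{N_i}e_K=[N_i:N_j]^{-1}e_K$ for $i\ge j$. The same holds for $(K_L,\chi_L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $1+x$ and $1+x'$ be elements of $H$ with $x,x'=O(\alpha)$. Their commutator $\gamma$ is $1+[x,x']+O(\alpha^3)$, and $x,x'$ are skew up to $O(\alpha^2)$. Hence $\gamma\in K_H$ and
\begin{equation}\label{comm}
\chi_K(\gamma)=\psi_E(\tr Yxx').
\end{equation}
For elements of $K_H$ the right side is $1$. Moving a factor $k_-$ past a factor $k'_+$ therefore does not change $\chi$ of the positive part. This proves (1).

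The lattices $\Lambda_{>0}$ and $\Lambda_{\le0}$ annihilate each other. Suppose that $y\in\fg_{>0}$ annihilates $\Lambda_{\le0}$. For $a\in\alpha\fA_{\le0}$ we have $1=\psi(\{y,a-a^*\})=\psi_E(\tr([Y,y]a))$. So $[Y,y]\in\alpha\beta\fA$. Along each diagonal, the entries of $y$ are partial sums of those of $[Y,y]$, up to sign. Hence $y\in\alpha\fA$. The rest of (2) follows by duality.

An element $u\in N_{j+1}$ is $1+O(\alpha)$, so it normalizes $K$. By \eqref{comm} and (2), it fixes $\chi_K$ only if $u\in N_j$. This gives (3) for $i=j+1$. If $K'$ is the group of level $j+1$, then $e_{K'}e_K=e_{N_{j+1}}e_K$ and $e_Ke_{K'}=e_Ke_{N_{j+1}}$. So $e_Ke_{N_i}e_K=e_Ke_{K'}e_{N_i}e_{K'}e_K$ for $i>j$, and (3) follows by induction on $i-j$. The same argument applies to $K_L$.
\end{proof}

For a vector $v$ in a smooth representation $\sigma$ of $G$ we have $e_Kv=e_{N_j}v$ for large $j$. By (3), $e_K\sigma$ injects into $\sigma_{N,\chi}$. Consequently
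\begin{equation}\label{generic}
\sigma_{N,\chi}\ne0\iff e_K\sigma\neq0\ \text{ for all large }j .
\end{equation}
In particular the contragredient of a $\chi$-generic representation is $\chi^{-1}$-generic.

\subsection{Evaluation of the transform}
Let $\Phi_K\in\Omega$ be supported on $V_-(V\cap K_H)$, with $\Phi_K(vk)=\chi(v)^{-1}\chi_K(k)^{-1}$. A central element $z$ of $G$ normalizes $K_H$ and preserves $\chi_K$.

\begin{lemma}\label{eval}
For large $j$, the vector $\Phi_K$ is fixed by $K$, and $\Omega(z)\Phi_K=\mu(z)^{-r}\Phi_K$. There is a constant $C_j>0$, independent of $s$, such that
\[
A(f,\Phi_K)(1)=C_j\,\lambda(f(1))
\]
for every $f\in I(\tau,s)$ that transforms by $\chi_K$ under $K_H$.
\end{lemma}

\begin{proof}
The first assertion is trivial for odd $n$, so let $n$ be even. The Heisenberg pairing matches units of degrees $k$ and $1-k$, and the lattices $\alpha\beta^k\cO$ and $\alpha\beta^{1-k}\cO$ are dual for $\psi_E$. So $\Phi_K$ spans the $\chi_K^{-1}$-eigenspace of $V\cap K_H$. Hence $K$ and $z$ act on it by scalars.

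Evaluating at $1$ and using \eqref{weil}, we find the scalar $\mu(z)^{-r}$ for $z$ and the scalar $1$ on $K\cap P'$. The form $\Phi\mapsto\int_{V_+}\Phi$ is invariant under the unipotent radical opposite to $P'$, and it is positive on $\Phi_K$. So the scalar is $1$ on all of $K$.

Now let $n$ be arbitrary. By the same duality of lattices, Lemma~\ref{exchange}(3) applies to $f$ in the first part of the chain. In the second part, the images of $K_H$ in $\cY$ and $\cX$ contain $\Lambda_{k+1}$ and $\Lambda_{-k}$, and they annihilate each other. By Lemma~\ref{rodier}(2) the first is the annihilator of the second. Thus $\lambda^\flat(f)$ is a fixed positive multiple of $\lambda(f(1))$. Finally, the integrand defining $A(f,\Phi_K)(1)$ is constant on the support of $\Phi_K$.
\end{proof}

\subsection{A test section}
Fix $\xi_0\in\tau$ with $\lambda(\xi_0)=1$, and let $\xi$ be its projection to the $\chi_L$-eigenspace of $K_L$. For large $j$ we have $\lambda(\xi)=1$, together with the following two properties.
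\begin{enumerate}
\item[(a)] $\xi$ is fixed by the elements $1+O(\alpha)$ of $E[Y]$. Indeed, they preserve $(K_L,\chi_L)$, and they fix $\xi_0$ because they are lower triangular and so tend to $1$.
\item[(b)] If $g$ has last row $(0,\dots,0,1)$ and $\lambda(\tau(g)\xi)\ne0$, then $g\in N_{\GL_n}K_L$. Indeed, for $g=\diag(g',1)$ with $g'\in\GL_k(E)$, equivariance under column $k+1$ of $K_L$ forces the last row of $g'$ to be that of an element of $K_L\cap\GL_k(E)$. Now descend on $k$.
\end{enumerate}

Let $f_s$ be the section supported on $PK_H$ with
\[
f_s(pk)=\chi_K(k)\,\nu(m(p))^{s+n/2}\,\tau(m(p))\xi .
\]
For $k\in K_H$ the Lagrangian $k^{-1}L$ is the graph of an element of $K$. So $PK_H=PK$, and the restriction of $f_s$ to $G$ is supported on $K$.

\begin{proposition}\label{test}
Fix a central element $z\ne1$ of $G$. For large $j$ the following hold.
\begin{enumerate}
\item $A(f_s,\Phi_K)$ is supported on $NK$, and $A(f_s,\Phi_K)(uk)=C_j\,\chi(u)\chi_K(k)$.
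\item $\lambda(M(s)f_s(z))=\omega_\tau(1-z)\,|1-z|^{n(s-1/2)}\vol(K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The values on $NK$ are given by Lemma~\ref{eval}. Suppose that $A(f_s,\Phi_K)(g)\ne0$. Then $\lambda(f_s(hg))\ne0$ for some $h\in VN$. So there is $k\in K$ such that $p=hgk$ lies in $J\cap P$ and $\lambda(\tau(m(p))\xi)\ne0$.

Since $p$ fixes $e_1^+$, the last row of $m(p)$ is $(0,\dots,0,1)$. By (b), $m(p)\in N_{\GL_n}K_L$. The image of $p$ in $G$ lies in $P'$ by \eqref{stab}, and it agrees with $m(p)$ on $X_r$. Hence this image lies in $NK$, and so does $g$.

(2) Put $\zeta=z/(z-1)$. Then $\zeta+\bar\zeta=1$ and $\bar\zeta^{-1}=1-z\in\cO$. Substitute $x=zk$ in \eqref{conv}, and use $1-zk=(1-z)(1+\zeta(k-1))$. This gives
\[
\lambda(M(s)f_s(z))=\omega_\tau(1-z)\,|1-z|^{n(s-n/2)}\int_K\chi_K(k)^{-1}\,\lambda\bigl(\tau(1+\zeta(k-1))\xi\bigr)\,dk .
\]
Write $k=(1+x)(1+y)$, where $1+x=\Cay(x')$ with $x'\in\Lambda_{>0}$, and $1+y=\Cay(y')$ with $y'\in\Lambda_{\le0}$. The measure $dk$ is a multiple of $dx'\,dy'$. We have
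\[
1+\zeta(k-1)=(1+\zeta x)(1+\zeta y)\bigl(1+\zeta\bar\zeta xy+O(\alpha^3)\bigr).
\]
As $\tr Yx\in E^0$, the first factor contributes $\psi_E(\zeta\tr Yx)=\psi(\tr Yx)=\chi_K(k)$. The last factor lies in $K_L$. So the integrand equals
\[
\psi(\{x',\zeta\bar\zeta y'\})\,\lambda(\tau(1+\zeta y)\xi).
\]
By Lemma~\ref{rodier}(2), integration over $x'$ restricts $y'$ to $(\Lambda\cap\fg_Y)+(\zeta\bar\zeta)^{-1}\Lambda_{\le0}$. Since $\dim_F\fg_{\le0}/\fg_Y=n(n-1)/2$, this sublattice has index $|1-z|^{-n(n-1)/2}$ in $\Lambda_{\le0}$.

For $y'$ in this sublattice, $1+\zeta y$ is the product of an element as in (a) and a lower triangular element of $K_L$. Both fix $\xi$. So the integral over $K$ is $|1-z|^{n(n-1)/2}\vol(K)$, which proves (2).
\end{proof}

\section{Proof of Theorem~\ref{main}}

\subsection{Goodness}
Let $f=f_{1/2}$ be the test vector. The translate of $Mf$ by $z$ transforms by $\chi_K$ under $K_H$. So Lemma~\ref{eval} and Proposition~\ref{test}(2) give
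\begin{equation}\label{value}
A(Mf,\Phi_K)(z)=\mu(z)^{-r}\,\omega_\tau(1-z)\,C_j\vol(K).
\end{equation}
In particular $\cD(\tau)\ne0$. By Proposition~\ref{test}(1),
\begin{equation}\label{Ztest}
[A(Mf,\Phi_K),W^\vee]=Z(\tfrac12,f,\Phi_K,W^\vee)=C_j\,\frac{\vol(K)}{\vol(N_j)}\,(e_K^\vee W^\vee)(1).
\end{equation}
For a given $W^\vee$ and large $j$, the last factor is $W^\vee(1)$. So the pairing of Corollary~\ref{form} has zero kernel in $\cD^\vee$. That corollary is symmetric in $\tau$ and $\tau^\vee$, so the kernel in $\cD(\tau)$ is zero as well. This proves condition (3).

By Corollary~\ref{multone}, the space $\End_G(\cD(\tau))\subset\Hom_N(\cD(\tau),\chi)$ has dimension one. So the Bernstein centre acts on $\cD(\tau)$ by scalars, and its finitely generated subrepresentations have finite length. Let $\sigma$ be an irreducible subrepresentation. It is $\chi$-generic, so its contragredient $\sigma^\vee$ is $\chi^{-1}$-generic by \eqref{generic}.

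The pairing gives a surjection $\cD^\vee\to\sigma^\vee$. By Corollary~\ref{multone} for $\tau^\vee$ and exactness, its kernel has zero $(N,\chi^{-1})$-coinvariants. But the kernel is an invariant space of Whittaker functions, so it is zero. Hence $\cD^\vee$ is irreducible, and by symmetry so is $\cD(\tau)$. Thus $\tau$ is good.

\subsection{The constant}
By Corollary~\ref{multone} there is a constant $c_\tau$ with
\[
\int_N^{st}[W,uW^\vee]\,\chi(u)\,du=c_\tau\,W(1)W^\vee(1),\qquad W\in\cD(\tau),\ W^\vee\in\cD^\vee .
\]
The character $\omega_\tau$ is trivial on $F^\times$, and $a=(1-z)/\delta$ satisfies $a/\bar a=z$. So we can fix $z\ne1$ so close to $1$ that $\omega_\tau(1-z)=\omega_\tau(\delta)$, that $\mu(z)=1$, and that $z$ acts trivially on $\cD(\tau)$.

Now take $j$ large and $W=A(Mf,\Phi_K)$, and choose $W^\vee=e_K^\vee W^\vee$ with $W^\vee(1)=1$. By \eqref{Ztest} and Lemma~\ref{rodier}(3), for every $i\ge j$,
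\[
\int_{N_i}[W,uW^\vee]\,\chi(u)\,du=C_j\vol(K)\,[N_i:N_j]\,(e_K^\vee e_{N_i}^\vee e_K^\vee W^\vee)(1)=C_j\vol(K).
\]
By \eqref{value}, $W(1)=W(z)=\omega_\tau(\delta)\,C_j\vol(K)$. Since $\delta^2\in F^\times$, we conclude that $c_\tau=\omega_\tau(\delta)^{-1}=\omega_\tau(\delta)$. This proves (MI). \qed

\appendix
\section{On the image of the local descent}

\begin{proposition}\label{GG}
As a representation of $G$, we have $(\cS\otimes\Omega)_V\simeq\ind_N^G\chi$.
\end{proposition}

\begin{proof}
Suppose that $\chi$ is trivial on the stabilizer of $\fc=h^{-1}\fc_0h$ in $V^\#$. Let $Y'$ be given by Lemma~\ref{relevant}. For $i<r'$ the algebra $\fv^\#$ contains all maps $\X/X_i^+\to X_i^+$. Hence $Y'e_i^+\equiv e_{i+1}^+$ modulo $X_i^+$, and the same holds for $Y'^*=\fc Y'\fc$. In particular $X_{r'}^+$ lies in the $(\cdot,\cdot)_\fc$-isotropic space $E[Y']e_1^+$.

We claim that $X_{r'}^+\cap\fc X_{r'}^+=0$. Let $a\neq0$ lie in this intersection. Applying a power of $Y'$, and then $\fc$ if necessary, we may assume that $a\notin X^+_{r'-1}$. The vectors $a$, $Y'a$ and $\fc a$ lie in $E[Y']e_1^+$, so $\langle a,a\rangle=\langle Y'a,a\rangle=0$. For odd $n$ this is impossible because $a$ is anisotropic. For even $n$ we have $\langle\cdot,a\rangle a\in\fv^\#$, so $\langle Y'a,a\rangle=\langle Ya,a\rangle\neq0$. This proves the claim.

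Thus the vectors $e_i^+$ and $\fc e_i^+$ with $i\le r'$ are independent, and their Gram matrix for $(\cdot,\cdot)_\fc$ is the same as for $\fc_0$. By Witt's theorem, some element of $Sh$ fixes $X_{r'}^+$ pointwise. Such an element lies in $J$. So only the orbit $(S\cap J)\bs J$ contributes to the coinvariants.

An element of $S\cap J$ is upper unitriangular on $X_{r'}^+$, hence also on $X_{r'}^-$. So it lies in $V_-N$ and has diagonal blocks $\bar u$ and $u$ with $u\in N$. It follows that $\chi$ is trivial on $S\cap J$. The elements $\diag(\bar u,u)$ show that $S\cap J$ maps onto $N$.

For even $n$, the group $S\cap V$ maps onto $V_-/V^\#$. Indeed, it contains $\left(\begin{smallmatrix}1&b\\\bar b&1\end{smallmatrix}\right)$ for all $b:X/X_r\to X_r$ with $\bar b=b^*$. So for either parity $\Omega_{S\cap V}$ is one-dimensional, given by evaluation at $1$, and $N$ acts on it by $\chi$. Therefore $(\cS\otimes\Omega)_V\simeq\ind_N^G\Omega_{S\cap V}=\ind_N^G\chi$.
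\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro image}]
By Proposition~\ref{GG}, $\widetilde\cD(\tau)$ is a quotient of $\ind_N^G\chi$. The contragredient of a non-zero quotient of $\ind_N^G\chi$ is a non-zero space of Whittaker functions. By \eqref{generic}, such a quotient therefore has non-zero $(N,\chi)$-coinvariants. By Corollary~\ref{multone}, those of $\widetilde\cD(\tau)/\cD(\tau)$ vanish. Hence $\widetilde\cD(\tau)=\cD(\tau)$, and we have a surjection
\[
q_\tau:(\cS\otimes\Omega)_V\simeq\ind_N^G\chi\longrightarrow\cD(\tau).
\]
The contragredient of $\cD(\tau)$ is $\cD^\vee$, so by Corollary~\ref{multone} such a map is unique up to a scalar.

The Bernstein centre of $H$ acts on $(\cS\otimes\Omega)_V$, and $q_\tau$ transforms by the character through which this centre acts on $I(\tau,-\frac12)$. So $\cD(\tau)$ determines this character, and hence $(\nu^{1/2}+\nu^{-1/2})\supp\tau$. This determines $\supp\tau$, and therefore $\tau$.

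Let $\sigma$ be a $\chi$-generic supercuspidal representation. As $G$ has compact centre, $\sigma$ is a direct summand of $\ind_N^G\chi$. By Propositions~\ref{GG} and~\ref{Sprop},
\[
(\ind_N^G\chi)_{N,\chi}\simeq\cS_{V_-N,\chi}\simeq\cS_{N_H,\chi}\simeq C_c^\infty(\Xi)_{N_{\GL_n},\psi_E}.
\]
By the definition of $A$, the form $a\mapsto q_\tau(a)(1)$ corresponds here to the composite of $C_c^\infty(\Xi)\to\tau$ with $\lambda$.

Take a non-zero class in $\sigma_{N,\chi}$, and represent it by a $(K_L,\chi_L)$-eigenvector $\varphi\in C_c^\infty(\Xi)$. The direct integral decomposition of $L^2(\Xi)$ provides an irreducible quotient $\tau$ of $C_c^\infty(\Xi)$ in which $\varphi$ has non-zero image. By Lemma~\ref{rodier}(3) for $K_L$, this image is non-zero in $\tau_{N_{\GL_n},\psi_E}$. So $\tau$ is generic. As $\tau^\vee$ is distinguished, so is $\tau$. The map $q_\tau$ attached to this quotient is non-zero on $\sigma$, and hence $\sigma\simeq\cD(\tau)$.
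\end{proof}

\end{document}
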